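\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}[thm]{Claim}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\Spec}{{\rm Spec \,}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}

\begin{document}

\title[Fixed points]{Wild inertia, fixed points, and the trace formula over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\parindent0cm
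\parskip5pt

\begin{abstract}
Let $X$ be a variety over a local field $K$, and let $\sigma$ be an element of the Weil group, for example of the wild inertia group. If $\sigma$ has nonzero Lefschetz number on $X$, then it fixes a point of $X(\bar K)$. If the residue characteristic $p$ divides the order of $\sigma$, its fixed points carry a $\Z[1/p]$-valued measure for which Grothendieck's trace formula holds for all $\ell$-adic sheaves.
\end{abstract}
\maketitle

{\bf Version fran\c{c}aise abr\'eg\'ee.}
On fixe un corps local $K$ de caract\'eristique r\'esiduelle $p$ et un \'el\'ement $\sigma$ de son groupe de Weil. Pour tout $K$-sch\'ema s\'epar\'e de type fini $X$, cet \'el\'ement agit \`a la fois sur $X(\bar K)$ et sur $H^*_c(\bar X,\Q_\ell)$. Nous comparons ces deux actions, sans hypoth\`ese sur la r\'eduction de $X$.

{\bf Th\'eor\`eme:} {\it Si la trace altern\'ee de $\sigma$ sur $H^*_c(\bar X,\Q_\ell)$ est non nulle, $\sigma$ a un point fixe dans $X(\bar K)$. Si $p$ divise l'ordre de $\sigma$, l'ensemble des points fixes porte une mesure finiment additive, \`a valeurs dans $\Z[1/p]$ et ind\'ependante de $\ell$, pour laquelle la formule des traces vaut pour tout faisceau $\ell$-adique constructible.}

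Le cas principal est celui de l'inertie sauvage. La d\'emonstration combine les alt\'erations de de Jong avec un argument de moyenne sur les disques et les couronnes, qui s'applique parce que le corps fixe de $\sigma$ est profond\'ement ramifi\'e.

\section{Introduction}

Let $K$ be a local field of any characteristic, with ring of integers $R$ and finite residue field $k$ of order $q$ and characteristic $p$. We fix an algebraic closure $\bar K$, and a prime $\ell\ne p$. The Weil group $W_K\subset G_K=\Aut(\bar K/K)$ consists of the elements which induce on $\bar k$ an integral power of the geometric Frobenius. The exponent is called the {\it degree}. The elements of degree $0$ form the inertia group $I$. A {\it variety} is a separated scheme of finite type over a field. For a variety $X/K$ and $\sigma\in W_K$, put
$$\Lambda(\sigma,X)=\sum_i(-1)^i\,\Tr\big(\sigma,H^i_c(\bar X,\Q_\ell)\big),\qquad L=\bar K^\sigma .$$
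So $X(L)$ is the set of fixed points of $\sigma$ in $X(\bar K)$.

Suppose that $X$ is smooth, projective and absolutely irreducible, and that $H^i(\bar X,\Q_\ell)$ has coniveau $\ge 1$ for $i\ge1$. Esnault \cite{E1} proved that a regular model of $X$ has $1$ modulo $q$ points over $k$. An arbitrary model still has a $k$-point, by \cite{E2} in characteristic $0$ and by \cite{EX} in general, but the congruence may fail \cite{EX}. In these theorems the action of $W_K$ on cohomology produces points of a special fibre. We show in this note that it produces points of $X$ itself, and that this is so for every variety and every element of $W_K$.

\begin{thm}\label{thm1}
Let $X$ be a variety over $K$ and let $\sigma\in W_K$. If $\Lambda(\sigma,X)\neq0$, then $\sigma$ has a fixed point in $X(\bar K)$.
\end{thm}

The theorem leads to a trace formula. Let $U\subset X$ be locally closed, and let $Y\to U$ be a right torsor under a finite group $G$. If $y\in Y(\bar K)$ lies over $x\in U(L)$, then $\sigma(y)=yg$ for some $g\in G$, whose conjugacy class $c(x)$ depends only on $x$. The finite unions of sets $\{x\in U(L),\ c(x)=c\}$, for varying $U,Y,c$, form a Boolean algebra. We call its members the {\it Galois subsets} of $X(L)$. If $\sF$ is a constructible $\bar\Q_\ell$-sheaf on $X$, the function $x\mapsto \Tr(\sigma,\sF_{\bar x})$ on $X(L)$ is a uniform $\ell$-adic limit of step functions for this algebra. So one can integrate it against any finitely additive $\Z[1/p]$-valued measure.

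The {\it order} of $\sigma$ is the supernatural order of the closed subgroup of $G_K$ which it generates. It is divisible by $p$ if $\sigma$ has nonzero degree, if $\sigma\neq1$ lies in the wild inertia group, and for almost all $\sigma\in I$ with respect to Haar measure.

\begin{thm}\label{thm2}
Let $X$ be a variety over $K$ and let $\sigma\in W_K$ have order divisible by $p$. There is a unique finitely additive measure $\mu_\sigma$ on the Galois subsets of $X(L)$, with values in $\Z[1/p]$, such that
\begin{equation}\label{formula}
\sum_i(-1)^i\,\Tr\big(\sigma,H^i_c(\bar X,\sF)\big)=\int_{X(L)}\Tr(\sigma,\sF_{\bar x})\,d\mu_\sigma(x)
\end{equation}
for all $\ell\neq p$ and all constructible $\bar\Q_\ell$-sheaves $\sF$ on $X$.
\end{thm}

In particular, the trace of such a $\sigma$ on cohomology is determined by the traces of this single element on the stalks. Here are two consequences. The first one says that the virtual representation of $I$ on cohomology, wild part included, is accounted for by points of $X$. We write $K^u$ for the maximal unramified extension of $K$.

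\begin{cor}\label{cor1}
For every variety $X/K$ there are finitely many finite extensions $K_j/K^u$ with $X(K_j)\neq\emptyset$, and $a_j\in\Q$, such that
$$\sum_i(-1)^i\,[H^i_c(\bar X,\Q_\ell)]=\sum_j a_j\,[\Ind_{G_{K_j}}^{I}\Q_\ell]$$
in the Grothendieck group of $\ell$-adic representations of $I$, tensored with $\Q$.
\end{cor}

The second one is a form of Esnault's congruence which involves no model.

\begin{cor}\label{cor2}
Let $X/K$ be smooth, projective and absolutely irreducible. Assume that $H^i(\bar X,\Q_\ell)$ has coniveau $\ge1$ for all $i\ge1$, or that $K$ has characteristic $0$ and $H^i(X,\sO_X)=0$ for all $i\ge1$. If $\sigma$ has degree $n>0$, then $\mu_\sigma(X(L))$ is an integer congruent to $1$ modulo $q^n$. Moreover, $X$ contains a finite subscheme which has a point over every maximal totally ramified extension of $K$.
\end{cor}

Over $\mathbb C((t))$, the analogue of Theorem \ref{thm1} for a generator of the Galois group follows from the trace formulas of Denef--Loeser \cite{DL}, Nicaise--Sebag \cite{NS} and Nicaise \cite{Ni}. In residue characteristic $p$, those formulas concern tame cohomology and need a tameness assumption. For elements of nonzero degree, $L$ is a tame valued field. Kartas \cite{Ka} used the theory of such fields to show that separably rationally connected varieties have a point over every maximal totally ramified extension of $K$. The main case for us is that of an inertia element of order divisible by $p$. There $L$ has extensions with defect, and neither method applies.

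The use of an equivariant alteration to compute $\Lambda(\sigma,X)$ on a special fibre is due to Ochiai \cite{Oc} and Vidal \cite{Vi}; see also Zheng \cite{Zh}. From \cite{E2} we take the idea of working on the quotient of the alteration. The step we add is to lift fixed points from the special fibre to the generic one. It rests on Tate's method of approximate traces, in the form given by Coates and Greenberg \cite{CG}. The passage from Theorem \ref{thm1} to Theorem \ref{thm2} follows Grothendieck's method, as presented in \cite[Rapport]{SGA4h}.

\section{Proof of Theorem \ref{thm1}}

Let $\bar R$ be the valuation ring of $\bar K$ and $\fm$ its maximal ideal. The field $L$ is perfect, and $\Sigma=\Gal(\bar K/L)$ is topologically generated by $\sigma$. As $G_K$ has no torsion, one has
$$\Sigma\simeq\prod_{r\in S}\Z_r,$$
where $S$ is the set of primes dividing the order of $\sigma$. So $\Sigma$ is a projective profinite group, and has cohomological dimension $\le1$.

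\begin{claim}\label{c1}
(i) The group $|L^\times|$ is dense in $\mathbb R_{>0}$.

(ii) For every finite extension $L'/L$ and every $\epsilon>0$, there is $e\in L'$ with $\Tr_{L'/L}(e)=1$ and $|e|\le1+\epsilon$.

(iii) One has $H^1(\Sigma,\bar K^\times/(1+\fm))=0$.
\end{claim}

\begin{proof}
In characteristic $p$, (i) holds because $L$ is perfect. For (ii), take any element of trace $1$ and extract a $p^m$-th root, with $m$ large.

In characteristic $0$, we first check that $\Sigma$ contains no ramification group $G_K^w$ in the upper numbering. Let $K'/K$ be unramified of degree $2$ and let $w>0$. By local class field theory, $G_K^w=G_{K'}^w$ surjects onto an open subgroup of the units of $K'$. This subgroup has $\Z_p$-rank $\ge2$, so $G_K^w$ is not procyclic. Thus $L$ does not have finite conductor, that is, it is deeply ramified in the sense of \cite[\S2]{CG}. Its ramification index is then infinite, which gives (i). Moreover, by {\it loc.~cit.}, the trace maps the maximal ideal of $L'$ onto that of $L$. Choose $a\in L$ with $(1+\epsilon)^{-1}\le|a|<1$, write $a=\Tr(b)$ with $|b|<1$, and put $e=b/a$.

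The discrete $\Sigma$-module $1+\fm$ is divisible. So the $m$-torsion of $H^2(\Sigma,1+\fm)$ is a quotient of $H^2(\Sigma,(1+\fm)[m])=0$ for all $m$, and $H^2(\Sigma,1+\fm)=0$. Now (iii) follows from Hilbert's Theorem 90.
\end{proof}

We call a semilinear action of $\Sigma$ on an $\bar R$-scheme {\it continuous} if the scheme is obtained by base change from the integers of a finite extension of $K$, in such a way that an open subgroup of $\Sigma$ acts through the factor $\bar R$ only.

\begin{claim}\label{c2}
Let $\sC$ be a projective semi-stable curve over $\bar R$ with smooth generic fibre, endowed with a continuous action of $\Sigma$. Every fixed point $y\in\sC(\bar k)$ is the specialization of infinitely many fixed points in $\sC(\bar K)$.
\end{claim}

\begin{proof}
Over the integers $R'$ of a large finite extension of $K$, the complete local ring at $y$ is $R'[[z]]$, or $R'[[z,w]]/(zw-c)$ with $0<|c|<1$. So the set $T\subset\sC(\bar K)$ of points specializing to $y$ is the open disc $|z|<1$ or the open annulus $|c|<|z|<1$. It is stable under $\Sigma$. All analytic functions below are defined over finite extensions of $K$. The group $\Sigma$ acts on them by $(\gamma f)(\gamma x)=\gamma(f(x))$, with open stabilizers.

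We first find a $\Sigma$-stable subset $D\subset T$ with a coordinate $z$, such that for all $\gamma\in\Sigma$
\begin{equation}\label{approx}
\gamma z=a_\gamma z+h_\gamma,\qquad a_\gamma\in\bar R^\times,\qquad \|h_\gamma\|<1 .
\end{equation}
Here either $D$ is a closed disc centered at $z=0$ and $\|h\|=\sup_D|h|/\sup_D|z|$, or $D$ is a closed annulus $\rho_1\le|z|\le \rho_2$ with $\rho_1<\rho_2$ and $\|h\|=\sup_D|h/z|$.

Suppose that $T$ is a disc. Each $\gamma z$ is again a coordinate on $T$, so it has the form $\sum_i b_iz^i$ with $|b_0|<1$, $|b_1|=1$ and all $|b_i|\le1$. There are finitely many functions $\gamma z$. Choose $\rho\in|\bar K^\times|$ smaller than $1$ and larger than all the corresponding $|b_0|$. The disc $D=\{|z|\le \rho\}$ is stable and satisfies \eqref{approx}.

Suppose that $T$ is an annulus. Each $\gamma z$ is a coordinate on $T$, so it equals $uz(1+h)$ or $uw(1+h)$, with $u\in\bar R^\times$ and $|h|<1$ on $T$. If $\sigma z$ is of the first kind, so are all $\gamma z$. Then any closed subannulus $\rho_1\le|z|\le\rho_2$ is stable and satisfies \eqref{approx}. If $\sigma z$ is of the second kind, put $t=z/\sqrt c$. The circle $|t|=1$ is stable, and on it
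$$t(\sigma x)\equiv\alpha\cdot\sigma(t(x))^{-1}\ {\rm mod}\ \fm$$
for some $\alpha\in\bar k^\times$. As $\sigma$ acts on $\bar k$ by $s\mapsto s^{q^{-n}}$ with $n\in\Z$, the equation $s\cdot\sigma(s)=\alpha$ has a solution in $\bar k^\times$. The residue class $t\equiv s$ is then a $\Sigma$-stable open disc, to which the preceding paragraph applies.

In \eqref{approx}, the class of $a_\gamma$ in $\bar K^\times/(1+\fm)$ is well defined, and is a continuous cocycle in $\gamma$. By Claim \ref{c1}(iii), after multiplying $z$ by a constant, we may take all $a_\gamma$ equal to $1$. Let $L'/L$ be a finite extension such that $\Gal(\bar K/L')$ fixes $z$, and let $\theta<1$ bound the finitely many numbers $\|h_\gamma\|$. By Claim \ref{c1}(ii), there is $e\in L'$ of trace $1$ with $|e|\theta<1$. The function
$$z'=\sum_{\gamma\in\Gal(L'/L)}\gamma(e)\,\gamma z=z+\sum_{\gamma\in\Gal(L'/L)}\gamma(e)\,h_\gamma$$
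is $\Sigma$-invariant, and $\|z'-z\|<1$. So $z'$ is a coordinate on $D$ with the same image as $z$. It is therefore a $\Sigma$-equivariant bijection of $D$ onto a disc or an annulus in $\bar K$ centered at $0$. By Claim \ref{c1}(i), this disc or annulus contains infinitely many elements of $L$.
\end{proof}

Assume now that $X$ is affine and absolutely integral of dimension $d\ge1$. Let $\sX$ be an integral projective flat $R$-scheme whose generic fibre contains $X$ as a dense open subset. By de Jong's theorem \cite[Theorem~5.9]{dJ}, there are a finite normal extension $K'\subset\bar K$ of $K$ with ring of integers $R'$, a finite group $G$ with a surjection onto $\Aut(K'/K)$, and a $G$-equivariant tower of integral schemes
$$\sY=\sY_d\to\sY_{d-1}\to\dots\to\sY_0=\Spec R'$$
with the properties
\begin{itemize}
\item[(a)] each $\sY_i\to\sY_{i-1}$ is a projective semi-stable curve, with connected geometric fibres, which is smooth over a dense open subset;
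\item[(b)] there is a $G$-invariant alteration $\sY\to\sX$ over $R$, and the extension $K(\sY)^G/K(\sX)$ of function fields is purely inseparable.
\end{itemize}
Let $G^0$ be the kernel of $G\to\Aut(K'/K)$ and set $\sV=\sY/G^0$. This is a projective $R'$-scheme. For $R'$-schemes, a bar denotes the base change from $R'$ to $\bar R$, and points are taken over $R'$. The group
$$E=G\times_{\Aut(K'/K)}G_K$$
acts semilinearly on the tower $(\bar\sY_i)$, and $G_K=E/G^0$ acts on $\bar\sV$.

By Galois theory, $K(\sV)=K'\cdot K(\sY)^G$, which is purely inseparable over $K'(X)$ by (b). So there is a dense open $U\subset X$ whose preimage $V\subset\sV$ maps to $U\otimes_KK'$ by a finite universal homeomorphism. This gives a $G_K$-equivariant isomorphism
\begin{equation}\label{homeo}
H^*_c(\bar U,\Q_\ell)=H^*_c(\bar V,\Q_\ell).
\end{equation}

\begin{claim}\label{c3}
If $\Lambda(\sigma,U)\neq0$, then $\sigma$ has a fixed point in $\sV(\bar k)$.
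\end{claim}

\begin{proof}
Let $B=\sV\otimes_{R'}\bar k$, let $j$ be the inclusion of $V$ in the generic fibre of $\sV$, and let $\Psi=R\Psi(j_!\Q_\ell)$ be the complex of nearby cycles on $B$. It is constructible \cite[Th.~finitude, 3.2]{SGA4h}. By \eqref{homeo} and proper base change,
$$H^*_c(\bar U,\Q_\ell)=H^*(B,\Psi).$$
The action of $\sigma$ on the right-hand side is given by a semilinear automorphism $s$ of $B$, together with an isomorphism $s^*\Psi\simeq\Psi$.

Let $n$ be the degree of $\sigma$. The composite of one of $s$, $s^{-1}$ with the absolute $q^{|n|}$-Frobenius is a $\bar k$-morphism $\Phi:B\to B$. It is a finite universal homeomorphism, and it has the same fixed closed points as $s$. The absolute Frobenius acts trivially on \'etale cohomology, and $\Phi^!=\Phi^*$. So $\sigma$ acts on $H^*(B,\Psi)$ through a cohomological correspondence supported on the graph of $\Phi$ or on its transpose. If there is no fixed point, this support does not meet the diagonal. Since $B$ is proper, the trace is then $0$ by the Lefschetz--Verdier formula \cite[III, \S4]{SGA5}.
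\end{proof}

\begin{claim}\label{c4}
If $\sigma$ has a fixed point in $\sV(\bar k)$, then $X(L)$ is Zariski dense in $X$.
\end{claim}

\begin{proof}
One has $\sV(\bar k)=\sY(\bar k)/G^0$. So there is $y\in\sY(\bar k)$ whose stabilizer in $E$ contains a lifting of $\sigma$. The stabilizer is closed, so its image in $G_K$ contains $\Sigma$. Since $\Sigma$ is projective, the inclusion $\Sigma\subset G_K$ lifts to a continuous homomorphism from $\Sigma$ to this stabilizer. We obtain a continuous action of $\Sigma$ on the tower $(\bar\sY_i)$ which fixes the images $y_i$ of $y$.

We show by induction on $i$ that the set $P_i$ of fixed points in $\sY_i(\bar K)$ specializing to $y_i$ is Zariski dense. This is clear for $i=0$. Let $b\in P_{i-1}$ lie in the open subset over which $\sY_i\to\sY_{i-1}$ is smooth. By properness, $b$ extends to a fixed $\bar R$-point. The fibre of $\sY_i$ over it is a curve as in Claim \ref{c2}, with the fixed point $y_i$. So $P_i$ meets the irreducible curve above $b$ in an infinite set. As such $b$ are dense, $P_i$ is dense.

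The map $\sY(\bar K)\to\sX(\bar K)$ is $\Sigma$-equivariant, because the alteration is $G$-invariant. It sends $P_d$ to a dense set of $L$-points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We assume $X(L)=\emptyset$ and show $\Lambda(\sigma,X)=0$ by induction on $\dim X$, for all local fields at once. We are free to replace $K$ by a finite extension contained in $L$, and $X$ by its reduced subscheme. By additivity and induction, we may also remove from $X$ a closed subset of smaller dimension, and treat the connected components separately. As $L$ is perfect, we may thus assume that $X$ is smooth and affine, and that $X\otimes L$ is connected.

Then $\sigma$ permutes the components of $\bar X$ transitively. If there is more than one, it stabilizes none of them, and its trace is $0$. Otherwise $X$ is absolutely integral, and $\dim X\ge1$ since $X(L)=\emptyset$. Claims \ref{c3} and \ref{c4} give $\Lambda(\sigma,U)=0$, and $\Lambda(\sigma,X\setminus U)=0$ by induction.
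\end{proof}

\section{Proof of Theorem \ref{thm2} and of the corollaries}

Let $U$ be a variety over $K$ and $Y\to U$ a right torsor under a finite group $G$. We let $G\times W_K$ act on $Y(\bar K)$ by $(g,\sigma)y=\sigma(y)g^{-1}$, and on $H^*_c(\bar Y,\Q_\ell)$ by transport of structure. Write $\Lambda(g,\sigma)$ for the alternating trace. If $c$ is the conjugacy class of $g$ and $Z_g$ is its centralizer, put
$$m(c)=\Lambda(g,\sigma)/|Z_g|.$$

Suppose that all primes dividing the order of $g$ lie in $S$. Then $\sigma\mapsto g$ extends to a continuous homomorphism $\Sigma\to G$. Twisting $Y$ by it, we get a finite \'etale cover $Y^g$ of $U$, defined over a finite extension of $K$ in $L$, on which $\sigma$ acts as $(g,\sigma)$ does on $Y$. In particular
\begin{equation}\label{twist}
\Lambda(g,\sigma)=\Lambda(\sigma,Y^g).
\end{equation}
If $\sigma$ has nonzero degree, then $S$ contains all primes, and this applies to all $g$.

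\begin{claim}\label{c5}
For all $(g,\sigma)\in G\times W_K$, the number $\Lambda(g,\sigma)$ is rational and independent of $\ell\ne p$.
\end{claim}

\begin{proof}
By \cite[Theorem~B]{Oc} and \cite[\S4]{Vi}, the Lefschetz number of an element of positive degree on a variety over a local field is an integer independent of $\ell$. With \eqref{twist}, this settles the case of positive degree. In general, choose $\varphi\in W_K$ of degree $1$. The sequence $\Lambda(g,\sigma\varphi^n)$, $n\in\Z$, satisfies a linear recurrence with nonzero characteristic roots. Its terms are integers independent of $\ell$ for $n$ large. So its minimal recurrence has rational coefficients independent of $\ell$, and running it backwards gives the claim for $n=0$.
\end{proof}

For a representation $M$ of $G$, let $\sF_M$ be the associated sheaf on $U$. For $x\in U(L)$ one has $\Tr(\sigma,\sF_{M,\bar x})=\Tr(c(x),M)$.

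\begin{claim}\label{c6}
The numbers $m(c)$ lie in $\Z[1/p]$. Let $A$ be $\bar\Q_\ell$ or a finite commutative local ring of residue characteristic $\ell$, and let $M$ be an $A[G]$-module which is free of finite rank over $A$. Then
\begin{equation}\label{sum}
\Tr\big(\sigma,R\Gamma_c(\bar U,\sF_M)\big)=\sum_cm(c)\,\Tr(c,M).
\end{equation}
\end{claim}

\begin{proof}
For $A=\bar\Q_\ell$, this follows from $H^*_c(\bar U,\sF_M)=(H^*_c(\bar Y,\Q_\ell)\otimes M)^G$ by averaging over $G$.

For the rest we use noncommutative traces \cite[Rapport, \S\S4--5]{SGA4h}. The complex $P_N=R\Gamma_c(\bar Y,\Z/\ell^N)$ is perfect over $\Z/\ell^N[G]$, and $\sigma$ acts $G$-linearly on it. The trace of $\sigma$ over this ring is a combination of conjugacy classes. These traces are compatible as $N$ varies, so we may write their limit as $\sum_c a_c[c^{-1}]$ with $a_c\in\Z_\ell$. For $g\in c$, the trace of $(g,\sigma)$ on $P_N$ over $\Z/\ell^N$ is $|Z_g|a_c$. If $\ell^NA=0$, then $R\Gamma_c(\bar U,\sF_M)$ is the complex of derived $G$-coinvariants of $P_N\otimes M$, and the trace of $\sigma$ on it is $\sum_ca_c\Tr(c,M)$. Both identities reduce to a computation on the free module of rank one. The first one gives $m(c)=a_c\in\Z_\ell$, and the second one gives \eqref{sum}. By Claim \ref{c5}, $m(c)$ is a rational number which lies in $\Z_\ell$ for every $\ell\neq p$.
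\end{proof}

\begin{claim}\label{c7}
Assume $p\in S$. If $m(c)\neq0$, then $c=c(x)$ for some $x\in U(L)$.
\end{claim}

\begin{proof}
Let $g\in c$. If all primes dividing the order of $g$ lie in $S$, Theorem \ref{thm1} and \eqref{twist} give $y\in Y(\bar K)$ with $\sigma(y)=yg$. We take for $x$ its image in $U$.

Otherwise, some prime $r\notin S$ divides the order of $g$. We show $\Lambda(g,\sigma)=0$, by the usual argument from Brauer theory. As $r\ne p$, Claim \ref{c5} allows us to take $\ell=r$. Write $g=g_1g_2$, where $g_1\neq1$ is the $\ell$-part of $g$, and let $H=\langle g_1\rangle$. Since $\Sigma$ has order prime to $\ell$ and acts continuously, $(g_2,\sigma)$ is an automorphism of finite order prime to $\ell$ of the perfect $\Z/\ell^N[H]$-complex $P_N$. Let $A$ be an unramified local extension of $\Z/\ell^N$ containing the roots of unity of that order. Then $P_N\otimes A$ is a direct sum of perfect $A[H]$-complexes on each of which $(g_2,\sigma)$ is a scalar. The ring $A[H]$ is local, so each summand is represented by a bounded complex of finite free $A[H]$-modules. On such a module $g_1$ has trace $0$ over $A$. Hence $\Lambda(g,\sigma)\equiv0$ modulo $\ell^N$ for all $N$.
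\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $f:X(L)\to\bar\Q_\ell$ be a step function for the Galois subsets. There are a finite partition of $X$ into locally closed subsets $U$, a torsor under a finite group $G_U$ on each $U$, and class functions $f_U$ on $G_U$, such that $f(x)=f_U(c(x))$ on $U(L)$. We set
\begin{equation}\label{int}
\int f\,d\mu_\sigma=\sum_U\sum_cm_U(c)f_U(c),
\end{equation}
where $m_U$ is the function $m$ of the torsor on $U$.

This does not depend on the choices. Indeed, refining the partition does not change the sum, by additivity of cohomology with compact supports. Next, suppose that we replace a torsor by one which induces it, and $f_U$ by its pull-back. This does not change the sum either: $f_U$ is a linear combination of characters, and the left-hand side of \eqref{sum} depends only on the sheaf. Taking common refinements and products of torsors, we are left with two choices which differ only in the functions $f_U$. These agree on all classes $c(x)$, so they give the same sum by Claim \ref{c7}.

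Applied to characteristic functions, \eqref{int} defines a finitely additive measure $\mu_\sigma$. By Claims \ref{c5} and \ref{c6}, it is independent of $\ell$ and has values in $\Z[1/p]$.

Both sides of \eqref{formula} are additive in $X$. So we may assume that $\sF$ comes from a lisse sheaf $\sF_0$ of free modules over the integers of a finite extension of $\Q_\ell$. For every $N$, the sheaf $\sF_0/\ell^N$ is trivialized by a torsor under a finite group. Then \eqref{sum} and \eqref{int} show that the two sides of \eqref{formula} are congruent modulo $\ell^N$. So they are equal.

Finally, the characteristic function of a Galois subset is a linear combination of trace functions of sheaves $\sF_M$, extended by zero. This gives uniqueness.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
By Grothendieck's monodromy theorem, the function $\chi=\Lambda(-,X)$ on $I$ is a virtual character of a finite quotient. It has rational values by Claim \ref{c5}. Its support is compact, and by Theorem \ref{thm1} it is covered by the stabilizers of the points of $X(\bar K)$, which are open. So finitely many points $x_1,\dots,x_s$ suffice. Let $\Gamma$ be a finite quotient of $I$ through which $\chi$ factors and whose kernel fixes these points.

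Being a rational virtual character, $\chi$ takes the same value on all generators of a cyclic subgroup $C\subset\Gamma$. So it is a $\Q$-linear combination of the functions $\Ind_C^\Gamma\theta_C$, where $\theta_C$ is the characteristic function of the set of generators of $C$, and $C$ runs through the cyclic subgroups on whose generators $\chi$ does not vanish. By M\"obius inversion, $\theta_C$ is a $\Q$-linear combination of the characters $\Ind_{C'}^C1$ for $C'\subset C$. Each such $C'$ fixes one of the $x_i$. Its preimage in $I$ is therefore $G_{K_j}$ for a finite extension $K_j/K^u$ with $X(K_j)\ne\emptyset$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
By Theorem \ref{thm2}, $\mu_\sigma(X(L))=\Lambda(\sigma,X)$. This is an integer, as recalled in the proof of Claim \ref{c5}. The element $\sigma$ lifts the geometric Frobenius of the unramified extension of $K$ of degree $n$. Under the coniveau assumption, its eigenvalues on $H^i(\bar X,\Q_\ell)$ lie in $q^n\bar\Z$ for $i\ge1$, by \cite[Theorem~1.5 and Appendix]{E1}. As $H^0$ contributes $1$, the congruence follows.

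Under the second assumption we use \cite[Theorem~D]{Oc}: $\Lambda(\sigma,X)$ is also the alternating trace of $\sigma$ on the Weil representations attached to $D_{\rm pst}(H^i(\bar X,\Q_p))$. For $i\ge1$ the jumps of the Hodge filtration are $\ge1$. By weak admissibility, the slopes of Frobenius are $\ge1$ as well. So the integer $\Lambda(\sigma,X)-1$ is again divisible by $q^n$.

In both cases, Theorem \ref{thm1} shows that every element of degree $1$ has a fixed point. These elements form a compact set, so finitely many points suffice. Their fixed fields are exactly the maximal totally ramified extensions of $K$ in $\bar K$.
\end{proof}

\section{Remarks}

Theorem \ref{thm1} does not extend from $W_K$ to $G_K$. Let $X$ be the generic fibre of a smooth projective curve over $R$ whose special fibre is absolutely irreducible and has no $k$-point. Let $\varphi\in W_K$ have degree $1$. For $u\in\hat\Z^\times$, the element $\varphi^u$ has the same fixed points as $\varphi$, so it has none. The function $u\mapsto\Lambda(\varphi^u,X)$ on $\hat\Z$ factors through $\Z_\ell\times\Z/N$ for some $N$ prime to $\ell$. Choose a large integer $n$ prime to $\ell N$, and $u\in\hat\Z^\times$ with the same image as $n$. Then $\Lambda(\varphi^u,X)$ is the number of $\mathbb F_{q^n}$-points of the special fibre, which is not $0$.

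In characteristic $p$, one cannot remove the assumption on the order of $\sigma$ from Theorem \ref{thm2}. For $\sigma=1$, the constant sheaf and an Artin--Schreier sheaf on $\mathbb A^1$ have the same trace function, while their Euler characteristics are $1$ and $0$. The assumption enters only in Claim \ref{c7}.

One would of course like to have points which are fixed by the whole inertia group, or by the whole wild inertia group. This is what is at stake in the $C_1$ conjecture over $K^u$, and in the $p$-part of the index problem of \cite{ELW}. We do not obtain this. The averaging in Claim \ref{c2} needs Claim \ref{c1}(ii), which is false both for $K^u$ and for its maximal tame extension. Over these fields, a Galois stable disc need not contain a rational point.

\begin{thebibliography}{99}

\bibitem{CG} Coates, J., Greenberg, R.: Kummer theory for abelian varieties over local fields, Invent. Math. {\bf 124} (1996), 129--174.

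\bibitem{dJ} de Jong, A. J.: Families of curves and alterations, Ann. Inst. Fourier {\bf 47} (1997), 599--621.

\bibitem{SGA4h} Deligne, P.: Cohomologie \'etale (SGA $4\frac12$), Lecture Notes in Math. {\bf 569}, Springer, 1977.

\bibitem{DL} Denef, J., Loeser, F.: Lefschetz numbers of iterates of the monodromy and truncated arcs, Topology {\bf 41} (2002), 1031--1040.

\bibitem{E1} Esnault, H.: Deligne's integrality theorem in unequal characteristic and rational points over finite fields, with an appendix by P. Deligne and H. Esnault, Ann. of Math. {\bf 164} (2006), 715--730.

\bibitem{E2} Esnault, H.: Coniveau over $\mathfrak p$-adic fields and points over finite fields, C. R. Math. Acad. Sci. Paris {\bf 345} (2007), 73--76.

\bibitem{ELW} Esnault, H., Levine, M., Wittenberg, O.: Index of varieties over Henselian fields and Euler characteristic of coherent sheaves, J. Algebraic Geom. {\bf 24} (2015), 693--718.

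\bibitem{EX} Esnault, H., Xu, C.: Congruence for rational points over finite fields and coniveau over local fields, Trans. Amer. Math. Soc. {\bf 361} (2009), 2679--2688.

\bibitem{SGA5} Grothendieck, A., et al.: Cohomologie $\ell$-adique et fonctions $L$ (SGA 5), Lecture Notes in Math. {\bf 589}, Springer, 1977.

\bibitem{Ka} Kartas, K.: On geometrically $C_1$ fields, arXiv:2407.19986.

\bibitem{Ni} Nicaise, J.: A trace formula for varieties over a discretely valued field, J. reine angew. Math. {\bf 650} (2011), 193--238.

\bibitem{NS} Nicaise, J., Sebag, J.: Motivic Serre invariants, ramification, and the analytic Milnor fiber, Invent. Math. {\bf 168} (2007), 133--173.

\bibitem{Oc} Ochiai, T.: $\ell$-independence of the trace of monodromy, Math. Ann. {\bf 315} (1999), 321--340.

\bibitem{Vi} Vidal, I.: Th\'eorie de Brauer et conducteur de Swan, J. Algebraic Geom. {\bf 13} (2004), 349--391.

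\bibitem{Zh} Zheng, W.: Sur l'ind\'ependance de $l$ en cohomologie $l$-adique sur les corps locaux, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 42} (2009), 291--334.

\end{thebibliography}

\end{document}
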